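# Constant-Rate Local Decoding with Logarithmically Many Queries over Large Alphabets

Claude

*Autonomous unpublished manuscript*

**Abstract**

We construct asymptotically good locally decodable codes, in the standard (non-relaxed) sense, that encode binary messages over a large alphabet and make $O(\log n)$ queries. This matches the lower bound of Katz and Trevisan (STOC 2000), which holds over every alphabet. The same construction shows that their bound is tight up to a constant factor for every fixed number of queries.

The symbols of these codes have quasipolynomially many bits. A second construction achieves polylogarithmic query complexity with symbols of $n^\gamma$ bits, for any $\gamma>0$. At that symbol size we also construct asymptotically good *relaxed* locally correctable codes with $O(1)$ queries, which separates relaxed from full local decoding at constant rate. All three families are explicit and approach the Singleton bound. The question for binary alphabets remains open.

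## 1 Introduction

A locally decodable code (LDC) is a map $C:\{0,1\}^k\to\Sigma^n$ such that any message bit can be recovered from a few symbols of a corrupted codeword. Write $\Sigma=\{0,1\}^b$, so that the rate is $k/(nb)$. Katz and Trevisan [KT00] introduced this model and proved that a $q$-query LDC has rate $O(n^{-1/q})$, whatever the alphabet. In the asymptotically good regime, where the rate and the fraction of errors are constant, their argument forces $q=\Omega(\log n)$. The best published construction in this regime, due to Kopparty, Meir, Ron-Zewi, and Saraf [KMRS17], makes $2^{O(\sqrt{\log n\log\log n})}$ queries. It is a central open problem whether polylogarithmically many suffice, and to our knowledge this was not known over any alphabet.

Much more is known about *relaxed* locally decodable and correctable codes (RLDCs and RLCCs) [BGH+06, GRR20], whose decoders may give up on a corrupted input. Kumar and Mon [KM24] constructed good binary RLCCs with polylogarithmic query complexity, and Cohen and Yankovitz [CY24] lowered it to $(\log n)^{2+o(1)}$. These results raise two questions. Can such efficiency be had without the relaxation? Is the relaxation provably useful at constant rate? Over large alphabets we answer both affirmatively.

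**Theorem** (informal, see Corollaries 4.1–4.3). *Fix $R\in(0,1)$ and $\varepsilon,\gamma>0$. For infinitely many $n$, there are explicit linear codes of each of the following kinds, with block length $n$ and rate at least $R$, that tolerate a $(1-R)/2-\varepsilon$ fraction of errors.*

1. *LDCs with $O(\log n)$ queries and symbols of $n^{O(\log n)}$ bits.*
2. *LDCs with $(\log n)^{1+2/\gamma+o(1)}$ queries and symbols of $n^{\gamma+o(1)}$ bits. Every bit of the codeword is also locally correctable.*
3. *RLCCs with $O(1)$ queries and symbols of at most $n^\gamma$ bits.*

The query complexity in item 1 is optimal among nonadaptive decoders. In item 2 the message length is polynomial in $n$. Small $\gamma$ gives small symbols, and large $\gamma$ brings the exponent of $\log n$ arbitrarily close to the optimal value $1$. Item 3 is impossible for full LDCs over any alphabet. We also show that for every fixed $q$, the optimal rate of a $q$-query LDC is $\Theta(n^{-1/q})$ (Theorem 3.3). Consequently, any improvement of the Katz–Trevisan bound must use the size of the alphabet.

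We stress two limitations. First, we count queries to symbols. Our decoders read more *bits* than that of [KMRS17], and we do not improve the bounds for binary codes. Second, the decoders in items 1 and 2 return one bit, as in the definition of [KT00], and not an entire symbol.

### 1.1 Techniques

Each construction first produces a code with rate close to $1$ and a small radius. A version of the distance amplification of [AEL95, KMRS17] then brings it near the Singleton bound.

#### 1.1.1 Prior Constructions

A multiplicity code [KSY14] stores the derivatives of order less than $s$ of an $m$-variate polynomial at every point of $\mathbb F^m$. Its rate can be close to $1$ when $s\gg m^2$. The corrector reads lines through the target point. One line reveals only a small part of the target symbol, so $s^{O(m)}$ lines are used in [KSY14] and $\exp(m)$ in [Kop15]. Each line has $n^{1/m}$ points, so no choice of $m$ brings the total below $2^{\Omega(\sqrt{\log n})}$.

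The relaxed correctors of [KM24, CY24] test a nested sequence of blocks around the target. Consecutive blocks have comparable sizes, so nearly $\log n$ levels must be tested.

#### 1.1.2 Our Constructions

**Cancellation.** Cut the message into parts, and spread a high-rate encoding of each part over a few positions. An adversary can erase those positions, so we also store sums of parts. Every part appears in one sum at *every* position. Each sum has $g\gg n$ terms, so the sums cost little rate. The decoder picks a random position, reads the relevant sum, and subtracts the other $g-1$ terms.

This subtraction needs only $O(\log n)$ queries, because a set of $O(\log n)$ positions contains $g$ nearly disjoint subsets. We arrange that all the terms of a sum live inside one such set, each on its own subset. The decoder reads the whole set except for the subset holding the desired part. It then sees almost all of the encoding of every other term.

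**One coset per bit.** For smaller symbols we return to multiplicity codes and change the basis in which a symbol is written. We choose a basis in which every bit is a derivative along a single direction, combined with a low-order derivative in the other directions. The direction is defined over a small extension field, so it lies in a low-dimensional subspace $V$ defined over the base field. We show that any other coset of $V$ determines the bit. The factor $\exp(m)$ then disappears from the query complexity, and $m$ can be as large as $\log n/\log\log n$.

**Few levels.** For relaxed correction we use nested blocks that grow by a factor $n^{1/c}$, for a constant $c$. A symbol with slightly more than $n^{1/c}$ bits takes part in enough parity checks to sample the next block, so each level costs $O(1)$ queries.

### 1.2 Related Work

**Constructions and lower bounds.** Table 1 compares our codes with earlier ones. Deshpande, Jain, Kavitha, Lokam, and Radhakrishnan [DJK+02] extended the Katz–Trevisan bound to adaptive decoders. Stronger bounds are known for small alphabets [KW04], but they degrade as the alphabet grows. Good binary RLDCs need $\Omega(\log n/\log\log n)$ queries [GGS26], so item 3 fails for binary codes. Grigorescu, Kumar, Manohar, and Mon [GKMM25] exhibit particular RLDCs that are not LDCs. Our separation instead gives parameters that no LDC can attain.

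| Notion | Bits per symbol | Query complexity | Due to |
|---|---|---|---|
| LDC | $1$ | $n^\varepsilon$ | [KSY14] |
| LDC | $1$ | $2^{O(\sqrt{\log n\log\log n})}$ | [KMRS17] |
| LDC | $n^{\gamma+o(1)}$ | $(\log n)^{1+2/\gamma+o(1)}$ | this work |
| LDC | $n^{O(\log n)}$ | $O(\log n)$ | this work |
| RLCC | $1$ | $O(\log^{69}n)$ | [KM24] |
| RLCC | $1$ | $(\log n)^{2+o(1)}$ | [CY24] |
| RLCC | $n^\gamma$ | $O(1)$ | this work |

Table 1: Asymptotically good codes with block length $n$.

**Large alphabets.** Private information retrieval yields LDCs over large alphabets with very few queries, but with vanishing rate (see e.g. [DG16]). Closest to item 2 is the work of Kopparty [Kop15], who gives a constant-query scheme over large alphabets with inverse polynomial rate. We use his idea of restricting low-order derivatives to the query set, together with the polynomial itself. Reaching extension-field points through derivatives at subfield points also appears in multipoint evaluation [BGKM22].

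**Coded caching.** The cancellation idea comes from coded caching [MN14]. Our sums follow the multi-access scheme of Muralidhar, Katyal, and Rajan [MKR21], and MDS-coded storage was used in that setting by Namboodiri and Rajan [NR22]. We add shifts, which make every query uniform, and a Nisan–Wigderson design [NW94], which gives high rate and tolerance of errors.

## 2 Preliminaries

### 2.1 General Notation

Logarithms are to base $2$, and $[n]=\{1,\dots,n\}$. For $w,y\in\Sigma^n$, $\operatorname{dist}(w,y)$ is the fraction of *symbols* in which they differ. The indicator vector of a set $U$ is $\mathbf 1_U$. The coefficient of $\tau^h$ in a polynomial $P(\tau)$ is $[\tau^h]P$.

### 2.2 Error-Correcting Codes

**Definition 2.1.** A *code* with block length $n$ and symbol size $b$ is an injective map $C:\{0,1\}^k\to\Sigma^n$, where $\Sigma=\{0,1\}^b$. Its *rate* is $k/(nb)$. It is *linear* if it is $\mathbb F_2$-linear. A family of linear codes is *explicit* if generator matrices can be computed in time $\operatorname{poly}(nb)$.

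**Fact 2.2.**

1. If $t'\le t\le 2^\kappa$, the Reed–Solomon code over $\mathbb F_{2^\kappa}$ with length $t$ and dimension $t'$ corrects $e$ errors and $f$ erasures whenever $2e+f\le t-t'$.
2. ([Jus72]) For each $\eta>0$ there is $\beta>0$ such that explicit binary linear codes with rate at least $1-\eta$ and relative distance at least $\beta$ exist in every sufficiently large length.

### 2.3 Local Decoding and Correction

**Definition 2.3.** Let $M$ be a randomized algorithm that reads at most $q$ symbols of a word $w$. Suppose one of the following holds for all $x$ and $w$ with $\operatorname{dist}(w,C(x))\le\delta$. Then $C$ is a code of the corresponding kind with *query complexity* $q$ and *radius* $\delta$.

1. (LDC) Given $i\in[k]$, $M$ outputs $x_i$ with probability at least $2/3$.
2. (Bitwise LCC) Given $a\in[n]$ and $j\in[b]$, $M$ outputs the $j$th bit of $C(x)_a$ with probability at least $2/3$.
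3. (RLCC) Given $a\in[n]$, $M$ outputs either $C(x)_a$ or $\bot$ with probability at least $2/3$. If $w=C(x)$, it always outputs $C(x)_a$.

All of our algorithms are *nonadaptive*: their queries do not depend on earlier answers.

*Remark* 2.4. After Gaussian elimination, every message bit of a linear code appears as a bit of the codeword. A linear bitwise LCC therefore gives an LDC with the same parameters, and a linear RLCC gives an RLDC.

### 2.4 Multiplicities

For a polynomial $f$ and an exponent vector $i$ of total degree $|i|$, the *Hasse derivative* $f^{(i)}(X)$ is the coefficient of $Y^i$ in $f(X+Y)$. We write $\operatorname{mult}(f,a)\ge s$ if $f^{(i)}(a)=0$ for all $|i|<s$.

**Fact 2.5** ([DKSS13]).

1. $\operatorname{mult}(f^{(i)},a)\ge\operatorname{mult}(f,a)-|i|$.
2. For an affine map $A$, $\operatorname{mult}(f\circ A,a)\ge\operatorname{mult}(f,A(a))$.
3. If $f$ has multiplicity at least $s$ at every point of $\mathbb F^r$ and $\deg f<s|\mathbb F|$, then $f=0$.

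### 2.5 Samplers

**Fact 2.6** ([Gil98, Alo21]). There are constants $\Delta$ and $c_0>0$ and, for every $n$, an explicit $\Delta$-regular multigraph on $[n]$ with the following property. For all $E\subseteq[n]$ and $\eta>0$, a uniformly random walk $(a_1,\dots,a_D)$ has more than $(|E|/n+\eta)D$ terms in $E$ with probability at most $2\exp(-c_0\eta^2D)$.

A multiset $S$ in a finite $\mathbb F_2$-vector space $V$ is *$\lambda$-biased* if every nontrivial character has average at most $\lambda$ in absolute value on $S$. This property is preserved by surjective linear maps and by unions of multisets.

**Fact 2.7** ([AGHP92]). There are explicit $\lambda$-biased multisets of size $O(\lambda^{-2}\log^2|V|)$.

If $S$ is $\lambda$-biased, $E\subseteq V$ has density $\rho$, and $\phi(a)=\Pr_{u\in S}[a+u\in E]$, then Parseval's identity gives
$$\mathbb E_{a\in V}\,(\phi(a)-\rho)^2\le\lambda^2\rho.\tag{1}$$

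## 3 Construction

Throughout this section, $\eta\le1/4$ and $1/\eta$ is a power of two.

### 3.1 Decoding by Cancellation

**Definition 3.1.** Let $D_1,\dots,D_g$ be subsets of $[\Lambda]$ of size $t$, and put $U_j=[\Lambda]\setminus D_j$. Let $\mathrm{Enc}:\mathbb F^{t'}\to\mathbb F^t$ be an injective linear map, where $\mathbb F=\mathbb F_{2^\kappa}$. A message of the *cancellation code* consists of *parts*
$$x(j,v)\in\mathbb F^{t'},\qquad j\in[g],\quad v\in\mathbb Z_n^\Lambda .$$
Index the coordinates of $\mathrm{Enc}(x(j,v))$ by $D_j$, and call them the *shares* of the part. The symbol at position $a\in\mathbb Z_n$ contains:

- the share $\mathrm{Enc}(x(j,v))_l$, for all $j$, all $l\in D_j$, and all $v$ with $v_l=a$;
- the sum $\displaystyle y_a(T)=\sum_{j\in[g]}x\big(j,\,T-a\mathbf 1_{U_j}\big)$, for all $T\in\mathbb Z_n^\Lambda$.

The message has $gt'n^\Lambda$ field elements, and each symbol has $gtn^{\Lambda-1}+t'n^\Lambda$. The rate is therefore
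$$\left(\frac t{t'}+\frac ng\right)^{-1}.\tag{2}$$

To decode $x(j,v)$, pick $a\in\mathbb Z_n$ uniformly. Query position $a$ and the positions $v_l+a$ for $l\in U_j$. Each query is uniformly distributed.

**Lemma 3.2.** *Let $T=v+a\mathbf 1_{U_j}$. Then $y_a(T)$ is the sum of $x(j,v)$ and one part $x(j',v')$ for each $j'\ne j$. For each such part and each $l\in D_{j'}\setminus D_j$, share $l$ is stored at the queried position $v_l+a$.*

*Proof.* The $j$th term of $y_a(T)$ is $x(j,v)$. The $j'$th term is $x(j',v')$ with $v'=T-a\mathbf 1_{U_{j'}}$. Take $l\in D_{j'}\setminus D_j$. Since $l\notin U_{j'}$ and $l\in U_j$, we have $v'_l=T_l=v_l+a$. This is where share $l$ is stored. $\square$

With a repetition code, this already matches the lower bound for every fixed $q$.

**Theorem 3.3.** *For all $q,n\ge2$, there is an explicit linear LDC with block length $n$, query complexity $q$, radius $1/(3q)$, and rate at least $n^{-1/q}/(q+1)$.*

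*Proof.* Let $\Lambda=\lceil qn^{1/q}\rceil$, and let the $U_j$ be all the subsets of $[\Lambda]$ of size $q-1$. Let $\mathrm{Enc}$ be the binary repetition code, so $t'=1$ and $t=\Lambda-q+1\le qn^{1/q}$. Then
$$g=\binom{\Lambda}{q-1}\ge\left(\frac{\Lambda}{q-1}\right)^{q-1}\ge n^{1-1/q},$$
and (2) gives the rate.

With probability at least $2/3$, none of the $q$ queries is corrupted. For $j'\ne j$ the set $D_{j'}\setminus D_j$ is nonempty, and one share determines a part. By Lemma 3.2, the decoder can subtract all the other terms from $y_a(T)$. $\square$

Repetition is too costly at constant rate. We avoid it by making the sets $D_j$ nearly disjoint.

**Theorem 3.4.** *For every $n\ge1/\eta$, there is an explicit linear LDC with block length $n$, rate at least $1-4\eta$, radius $\eta^2/36$, query complexity $O(\eta^{-2}\log n)$, and symbol size $n\le b\le n^{O(\eta^{-2}\log n)}$.*

*Proof.* Set
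$$r=\lceil\log(n/\eta)\rceil,\qquad t=r/\eta,\qquad h=6/\eta,\qquad \Lambda=th=6r/\eta^2,$$
and identify $[\Lambda]$ with $[t]\times[h]$. The fraction of functions $[t]\to[h]$ that agree with a given function in at least $r$ places is at most
$$\binom tr h^{-r}\le\left(\frac{et}{rh}\right)^r\le2^{-r}.$$
So we can greedily choose $g=2^r\ge n/\eta$ functions, any two of which agree in fewer than $r$ places. This takes time $\operatorname{poly}(h^t)\le\operatorname{poly}(n^\Lambda)$. Let $D_1,\dots,D_g$ be their graphs.

Let $\mathrm{Enc}$ be a Reed–Solomon code with length $t$ and dimension $t'=t-3r$, with $\kappa=\lceil\log t\rceil$. By (2), the rate is at least
$$\left(\frac1{1-3\eta}+\eta\right)^{-1}\ge1-4\eta.$$
There are at most $\Lambda+1$ queries, and $n\le b\le n^{O(\Lambda)}$.

Now suppose that at most a $\delta=\eta^2/36$ fraction of the positions is corrupted. The expected number of $l\in U_j$ for which position $v_l+a$ is corrupted is at most $\delta\Lambda=r/6$. By Markov's inequality, with probability at least $1-1/6-\delta\ge2/3$, there are fewer than $r$ such $l$ and position $a$ is intact.

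Assume this event, and consider *any* $j'\ne j$. By Lemma 3.2, the decoder sees all but fewer than $r$ shares of the $j'$th term. Fewer than $r$ of the shares it sees are wrong. Since $t-t'=3r$, it recovers this term by Fact 2.2. Subtracting all $g-1$ such terms from $y_a(T)$ leaves $x(j,v)$. $\square$

### 3.2 Correcting from a Single Coset

Let $Q\ge1/\eta$ be a power of two, and let $\mathbb F=\mathbb F_Q$. Let $m$ be sufficiently large in terms of $\eta$, and set
$$s=2m^2/\eta,\qquad d=Q(s-m).$$
Let $r$ be the least integer with $Q^r\ge2m/\eta$, and let $\mathbb K=\mathbb F_{Q^r}$. Then $s\le m|\mathbb K|$, and $r+1\le m$ because $m$ is large.

Our messages are the homogeneous polynomials $f\in\mathbb F[X_0,\dots,X_m]$ of degree $d$, together with $0$. Our positions are the $n=(Q^{m+1}-1)/(Q-1)$ points of projective space. We fix a representative in $\mathbb F^{m+1}$ for each point.

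For nonzero $a\in\mathbb F^{m+1}$, let $Z_a$ be the space of messages with $\operatorname{mult}(f,a)\ge s$. By homogeneity, $Z_a$ depends only on the projective point. Its codimension over $\mathbb F$ is at most
$$B=\binom{s+m-1}{m}.$$
Indeed, after a linear change of variables $a=(1,0,\dots,0)$. Then $f\in Z_a$ as soon as its $B$ monomials of degree less than $s$ in $X_1,\dots,X_m$ have coefficient zero.

**Definition 3.5.** A *simple functional at $a$* is a map
$$f\longmapsto\psi\Big([\tau^h]\,f^{(i)}(a+\tau v)\Big),$$
where $v\in\mathbb K^{m+1}$, $|i|<m$, $h+|i|<s$, and $\psi:\mathbb K\to\mathbb F_2$ is $\mathbb F_2$-linear.

**Lemma 3.6.** *A message $f$ lies in $Z_a$ if and only if every simple functional at $a$ vanishes on $f$.*

*Proof.* Write $f(a+Y)=\sum_jP_j(Y)$, with $P_j$ homogeneous of degree $j$. Then $f\in Z_a$ exactly when $P_j=0$ for all $j<s$. Hasse derivatives commute with translation, so
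$$[\tau^h]\,f^{(i)}(a+\tau v)=P^{(i)}_{h+|i|}(v).$$
This proves the forward direction.

Conversely, suppose all simple functionals at $a$ vanish on $f$, and let $j<s$. Then $P_j^{(i)}(v)=0$ for all $v\in\mathbb K^{m+1}$ and $|i|<m$: take $h=j-|i|$ if $|i|\le j$, and otherwise $P_j^{(i)}=0$. So $P_j$ has multiplicity at least $m$ on all of $\mathbb K^{m+1}$. Since $j<m|\mathbb K|$, Fact 2.5 gives $P_j=0$. $\square$

By Lemma 3.6, the simple functionals at $a$ span the $\mathbb F_2$-linear functionals that vanish on $Z_a$. Choose a basis among them. The symbol at $a$ lists the values of this basis on $f$, padded with zeros to $b=B\log Q$ bits. Thus *the symbol at $a$ is zero exactly when $f\in Z_a$.*

**Lemma 3.7.** *Let $V\subseteq\mathbb F^{m+1}$ be a subspace with basis $u_1,\dots,u_\ell$, and let $z\notin V$. If $f\in Z_{z+u}$ for all $u\in V$, then $f^{(i)}(Y_1u_1+\dots+Y_\ell u_\ell)$ is the zero polynomial for all $|i|<m$.*

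*Proof.* The polynomial
$$G(Y_0,\dots,Y_\ell)=f^{(i)}(Y_0z+Y_1u_1+\dots+Y_\ell u_\ell)$$
is homogeneous. By Fact 2.5, $G(1,Y_1,\dots,Y_\ell)$ has multiplicity at least $s-|i|>s-m$ at every point of $\mathbb F^\ell$. Its degree is at most $d=Q(s-m)$, so it is zero. Homogeneity gives $G=0$. Now set $Y_0=0$. $\square$

**Theorem 3.8.** *The code above is an explicit linear bitwise LCC with rate at least $1-2\eta$, query complexity $q=2mQ^2/\eta$, and radius $1/(6q)$. Its block length and symbol size satisfy*
$$Q^m\le n\le2Q^m,\qquad(2m/\eta)^m\le b\le(9m/\eta)^m\log Q.$$

*Proof.* If every symbol is zero, then $f(1,X_1,\dots,X_m)$ has multiplicity at least $s$ on $\mathbb F^m$. Since $d<Qs$, this forces $f=0$, so the encoding is injective. Using $n\le Q^m/(1-\eta)$ and $B\le(s+m)^m/m!$, the rate is
$$\frac{\binom{d+m}{m}}{nB}\ge(1-\eta)\left(\frac{s-m}{s+m}\right)^m\ge(1-\eta)\left(1-\frac{2m^2}{s}\right)\ge1-2\eta.$$
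The bounds on $b$ follow from $(s/m)^m\le B\le(e(s+m)/m)^m$.

There are at most $s\,4^m|\mathbb K|^{m+2}$ simple functionals at each point. This is $\operatorname{poly}(nb)$ because $|\mathbb K|\le2mQ/\eta$. The bases can therefore be found by Gaussian elimination, and the code is explicit.

Padding bits need no correction, so consider a simple functional at $a$ with direction $v$. Expand $v$ in a basis of $\mathbb K$ over $\mathbb F$, obtaining components $v_1,\dots,v_r\in\mathbb F^{m+1}$. Let
$$V=\operatorname{span}_{\mathbb F}(a,v_1,\dots,v_r).$$
The corrector picks $z$ uniformly from $\mathbb F^{m+1}\setminus V$ and queries the projective points of $z+V$. There are at most $Q^{r+1}\le q$ of them.

Suppose the encoding of $f$ is zero at all these points. Both $a$ and $v$ lie in the $\mathbb K$-span of $V$, so Lemma 3.7 shows that $f^{(i)}(a+\tau v)$ is the zero polynomial in $\tau$. Hence the target bit is zero. By linearity, the target bit is a fixed parity of the bits in the queried symbols. The corrector outputs that parity.

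For each $u\in V$, the vector $z+u$ is uniform on $\mathbb F^{m+1}\setminus V$. Since $\dim V\le m$, this set contains at least half of the nonzero vectors. If a $\delta\le1/(6q)$ fraction of the positions is corrupted, each query is corrupted with probability at most $2\delta$. The corrector therefore fails with probability at most $1/3$. $\square$

### 3.3 Relaxed Correction with Few Levels

The next construction follows the nesting strategy of [KM24], with expansion in place of local testability as in [CY24].

**Theorem 3.9.** *Fix $\eta$ and an integer $c\ge1$. For infinitely many $n$, there is an explicit linear RLCC with block length $n$, rate at least $1-2\eta$, constant radius, constant query complexity, and symbol size $\Theta(n^{1/c}\log^2n)$.*

*Proof.* Let $\omega\ge c/\eta$ be a fixed power of two, let $\mathbb F=\mathbb F_\omega$, and let $N$ be a large power of $\omega$. The positions form an $\mathbb F$-vector space $V_c$ of size $n=N^c$. Fix subspaces
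$$\{0\}=V_0\subset V_1\subset\dots\subset V_c,\qquad|V_j|=N^j.$$
Take $\beta$ from Fact 2.2, and set $\delta=\beta/(4\omega)$ and $\lambda^2=\delta^2/(2N)$.

Take a $\lambda$-biased multiset in $V_c$ from Fact 2.7, repeated if necessary so that its size is $M=\Theta(N\log^2n)$. Projecting it onto each $V_j$ gives a $\lambda$-biased multiset $u_{j,1},\dots,u_{j,M}\in V_j$.

A symbol is a binary array indexed by $\mathbb F\times[M]$, so $b=\omega M$. Let $C_0\subseteq\{0,1\}^b$ be a linear code with rate at least $1-\eta$ and relative distance at least $\beta$. Our codewords are the words $y$ such that every symbol $y_a$ lies in $C_0$ and
$$\sum_{\alpha\in\mathbb F}y_{z+\alpha u_{j,p}}[\alpha,p]=0\qquad\text{for all }j\in[c],\ z\in V_c,\ p\in[M].\tag{3}$$
There are at most $\eta nb+cnM\le2\eta nb$ linear constraints, which gives the rate.

Let $a^*$ be the target position. The *level-$j$ test* on a word $w$ is as follows.

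1. Pick $a\in a^*+V_{j-1}$, $\alpha\in\mathbb F$, and $p\in[M]$ uniformly.
2. Query the $\omega$ positions $a+\alpha'u_{j,p}$ for $\alpha'\in\mathbb F$.
3. Reject if $w_a\notin C_0$, or if (3) fails for $j$, $p$, and $z=a-\alpha u_{j,p}$.

The corrector runs the test $\lceil8/(\beta\delta)\rceil$ times at each level. It outputs $\bot$ if any run rejects, and $w_{a^*}$ otherwise. It makes a constant number of queries and is always right on codewords.

For soundness, let $y$ be a codeword with $\operatorname{dist}(w,y)\le\delta$, and let $E=\{a:w_a\ne y_a\}$. We may assume $a^*\in E$. Let $\rho_j$ be the density of $E$ in $a^*+V_j$. Since $\rho_0=1$ and $\rho_c\le\delta$, some level $j$ has $\rho_{j-1}>\delta\ge\rho_j$. For $a\in a^*+V_j$, define
$$\phi(a)=\Pr_{\alpha'\ne0,\ p}\,[a+\alpha'u_{j,p}\in E].$$
Multiplication by $\alpha'\ne0$ is an automorphism of $V_j$, so these shifts form a $\lambda$-biased multiset.

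By (1) and Chebyshev's inequality, $\phi(a)>2\delta$ on at most a $\lambda^2/\delta=\delta/(2N)$ fraction of $a^*+V_j$. These points occupy at most a $\delta/2$ fraction of $a^*+V_{j-1}$. So with probability at least $\delta/2$, the level-$j$ test picks $a\in E$ with $\phi(a)\le2\delta$.

Fix such an $a$. If $w_a\notin C_0$, the test rejects. Otherwise $w_a$ and $y_a$ are distinct words of $C_0$, so they differ at $[\alpha,p]$ with probability at least $\beta$. The probability that $a+\alpha'u_{j,p}\in E$ for some $\alpha'\ne0$ is at most $\omega\phi(a)\le\beta/2$. Hence, with probability at least $\beta/2$, exactly one term of (3) is wrong and the test rejects.

Each run at level $j$ thus rejects with probability at least $\beta\delta/4$. All runs accept with probability at most $e^{-2}<1/3$. $\square$

### 3.4 Boosting the Radius

We adapt the transformation of [AEL95, KMRS17]. Using walks in place of edges keeps the query overhead small even when the initial radius is subconstant.

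**Lemma 3.10.** *Let $R_1\in(0,1)$. Let $C$ be an explicit linear code of one of the kinds in Definition 2.3, with block length $n_0$, symbol size $b_0$, rate $R_0$, radius $\delta_0$, and query complexity $q$. Let $D$ be the least integer with $D\ge1/\eta$ and $2\exp(-c_0\eta^2D)\le\delta_0/2$, and put $W=\Delta^{D-1}$. Assume $n_0\ge W/\eta$ and $b_0\ge D^2/\eta$.*

*Then there is an explicit linear code of the same kind with block length $n=\lceil n_0/W\rceil$, symbol size at most $2Wb_0/R_1$, rate at least $(1-2\eta)R_0R_1$, and radius $(1-R_1)/2-2\eta$. Its query complexity is*

- *$qD$ for an LDC,*
- *$O(qD^3\log D)$ for a bitwise LCC, and*
- *$O(qD^3W)$ for an RLCC.*

*Proof.* Append zero symbols to reach length $nW$. Identify the positions with the $nW$ walks $(a_1,\dots,a_D)$ in the graph of Fact 2.6.

Let $\kappa=\lceil\log D\rceil$ and $D'=\lceil R_1D\rceil$. Cut each old symbol into $\nu=\lceil b_0/(\kappa D')\rceil$ chunks of $\kappa D'\le D^2$ bits, padding the last one. Encode each chunk by the Reed–Solomon code over $\mathbb F_{2^\kappa}$ with length $D$ and dimension $D'$. Store the $l$th coordinates of these encodings at the new position $a_l$.

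Each vertex is the $l$th vertex of exactly $W$ walks, so a new symbol has $WD\kappa\nu$ bits. Our assumptions give
$$nW\le(1+\eta)n_0,\qquad D\kappa\nu\le(1+\eta)b_0/R_1.$$
The bounds on the rate and symbol size follow.

Given a received word $w$, define an old word $w^0$ by decoding each chunk to a nearest Reed–Solomon codeword, with a fixed rule for ties. One query to $w^0$ costs $D$ queries to $w$. If $w$ is a codeword, then so is $w^0$.

Suppose that at most a $(1-R_1)/2-2\eta$ fraction of $w$ is corrupted. By Fact 2.6, all but a $\delta_0/2$ fraction of the walks visit corrupted positions at most
$$\left(\frac{1-R_1}{2}-\eta\right)D\le\frac{D-D'}2$$
times. The symbols of those walks are decoded correctly. So $w^0$ has at most $\delta_0nW/2\le\delta_0n_0$ wrong symbols, and we may run the old algorithm on it. This proves the claim for LDCs.

For a bitwise LCC, a new bit depends on at most $D^2$ old bits. Correct each by a majority of $O(\log D)$ runs, and take a union bound.

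For an RLCC, a new symbol depends on at most $DW$ old symbols. Run the old corrector $\lceil\log(3DW)\rceil=O(D)$ times on each. Output $\bot$ if any run does, or if two runs on the same symbol disagree. Otherwise re-encode the recovered symbols. A wrong output requires all runs on some symbol to be wrong, which has probability at most $1/3$. On a codeword every run is correct. $\square$

## 4 Final Construction

Fix $R\in(0,1)$ and $0<\varepsilon<(1-R)/2$. Choose $\eta$ small enough that $R_1=R/(1-6\eta)$ satisfies
$$0<R_1<1,\qquad(R_1-R)/2+2\eta\le\varepsilon.$$
Then Lemma 3.10 turns a code of rate at least $1-4\eta$ into one with rate at least $R$ and radius at least $(1-R)/2-\varepsilon$. The Singleton bound shows that no radius above $(1-R)/2+o(1)$ is possible. Implied constants below depend on $R$, $\varepsilon$, and $\gamma$.

**Corollary 4.1** (Optimal LDCs). *For every sufficiently large $n$, there is an explicit linear LDC with block length $n$, rate at least $R$, radius $(1-R)/2-\varepsilon$, symbol size $n^{O(\log n)}$, and query complexity $O(\log n)$. Every nonadaptive LDC with constant rate and radius makes $\Omega(\log n)$ queries, over any alphabet.*

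*Proof.* The radius in Theorem 3.4 is constant, so $D$ and $W$ are constant in Lemma 3.10. Apply the lemma with $n_0=nW$. The lower bound is Proposition A.1. $\square$

**Corollary 4.2** (LDCs with small symbols). *For every $\gamma>0$ and infinitely many $n$, there is an explicit linear bitwise LCC, and hence an LDC, with block length $n$, rate at least $R$, radius $(1-R)/2-\varepsilon$, symbol size at most $n^{\gamma+o(1)}$, and query complexity at most $(\log n)^{1+2/\gamma+o(1)}$.*

*Proof.* In Theorem 3.8, let $m\to\infty$ and let $Q$ be the least power of two above $m^{1/\gamma}$. Then
$$\log n_0=(1+o(1))\frac{m\log m}{\gamma},\qquad\log b_0=(1+o(1))\,m\log m,\qquad q=O(m^{1+2/\gamma}).$$
The radius is $1/\operatorname{poly}(m)$, so $D=O(\log m)$ and $W=\operatorname{poly}(m)$. The hypotheses of Lemma 3.10 therefore hold for large $m$.

The resulting code has $n=n_0^{1-o(1)}$, symbol size at most $n^{\gamma+o(1)}$, and query complexity $m^{1+2/\gamma+o(1)}$. Finally, $m\le\log n$ for large $m$. $\square$

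**Corollary 4.3** (Constant-query RLCCs). *For every $\gamma>0$ and infinitely many $n$, there is an explicit linear RLCC with block length $n$, rate at least $R$, radius $(1-R)/2-\varepsilon$, symbol size at most $n^\gamma$, and query complexity $O(1)$.*

*Proof.* Apply Lemma 3.10 to Theorem 3.9 with $c>1/\gamma$. Both $D$ and $W$ are constant. $\square$

Together with Remark 2.4 and Proposition A.1, this separates RLDCs from LDCs at constant rate. The separation also holds against adaptive decoders, since constant-query adaptive LDCs have vanishing rate over every alphabet [DJK+02].

*Remark* 4.4. Taking $Q=1/\eta$ in Theorem 3.8, and applying the LDC case of Lemma 3.10, gives an intermediate point. It has the same rate and radius as above, $O(\log n\log\log n)$ queries, and symbol size $n^{O(\log\log n)}$.

*Remark* 4.5. The corrector of Theorem 3.8 needs only one parity from each symbol it queries. A binary LCC with constant rate and polylogarithmic query complexity would follow if the symbols could be stored, with constant overhead, so that each such parity could be read in polylogarithmically many bit probes. We do not know whether this is possible.

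## A The Katz–Trevisan Bound

The following bound is due to [KT00]. We give a second-moment proof in the style of [DJK+02] to make the dependence on $q$ explicit.

**Proposition A.1.** *Let $C$ be a possibly nonlinear LDC over any alphabet, with block length $n$, rate $R$, and radius $\delta$, whose decoder makes $q$ nonadaptive queries. Then*
$$R\le2\left(\frac{90q^2}{\delta n}\right)^{1/q}.$$
*In particular, $q=\Omega(\log n)$ when $R$ and $\delta$ are constant.*

*Proof.* Put $p=(90q^2/(\delta n))^{1/q}$. We may assume $p<1$.

Fix $i\in[k]$. At most $\delta n$ positions are queried with probability greater than $q/(\delta n)$. Answer all queries to those positions with the zero symbol, which is a permitted corruption. We obtain a distribution, independent of $x$, on pairs $(S,\chi)$ with $|S|\le q$ and $\chi:\Sigma^S\to\{\pm1\}$. Every position lies in $S$ with probability at most $q/(\delta n)$, and for all $x$,
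$$(-1)^{x_i}\,\mathbb E\big[\chi(C(x)|_S)\big]\ge1/3.$$

Let $P\subseteq[n]$ contain each position independently with probability $p$. The quantity
$$Z=\mathbb E_{(S,\chi)}\Big[\chi(C(x)|_S)\,p^{-|S|}\,\mathbf 1[S\subseteq P]\Big]$$
is determined by $P$ and $C(x)|_P$. Its mean over $P$ is $\mathbb E[\chi(C(x)|_S)]$.

Terms with disjoint sets are independent, and any two terms have covariance at most $p^{-q}$ in absolute value. Two independent samples of $S$ intersect with probability at most $q^2/(\delta n)$. Hence
$$\operatorname{Var}Z\le\frac{q^2}{\delta np^q}=\frac1{90}.$$
By Chebyshev's inequality, the sign of $Z$ gives $x_i$ with probability at least $9/10$.

Now let $x$ be uniform. Fano's inequality, applied to each $i$, shows that the entropy of $x$ given $(P,C(x)|_P)$ is at most $k/2$. The set $P$ is independent of $x$, and $C(x)|_P$ has expected length $pnb$ bits. Therefore $k/2\le pnb$, that is, $R\le2p$. $\square$
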